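\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[margin=27mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\demo}{\noindent\underline{\textit{Proof}}: }
\newcommand{\fin}{\hfill$\square$\medskip}
\newcommand{\head}[1]{\medskip\noindent\underline{\textit{#1}}: }

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\begin{document}

\title{The $p$-adic distance from torsion points\\ to a subvariety, as $p$ varies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Tate--Voloch and Scanlon, a torsion point which is not on a
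given subvariety cannot be arbitrarily close to it $p$-adically. We bound the
constant in these theorems in terms of $p$. A non-zero sum of $N$ roots of
unity, with integral coefficients of size at most $H$ in a number field of
degree $D$, has $p$-adic valuation at most $p^{9DN^4}\log_2(2H)$. For a
subvariety of an abelian variety over a number field, the corresponding
valuation is at most a fixed power of $p$. We give an application to the prime
factors of the norm of a polynomial in roots of unity.
\end{abstract}

{\def\thefootnote{\relax}
\footnotetext{\textbf{Math. Subj. Class. (2020)}: Primary 11J61, 11R18;
Secondary 11G10.}
\footnotetext{\textbf{Keywords}: sums of roots of unity, Tate--Voloch
conjecture, effective Nullstellensatz.}}

\begin{center}
\textbf{Introduction}
\end{center}

Let $p$ be a prime number and let $v$ be the valuation of $\C_p$ with
$v(p)=1$. Given $a_1,\dots,a_N\in\C_p$, Tate and Voloch \cite{TV} proved that
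$v(a_1\zeta_1+\dots+a_N\zeta_N)$ is bounded as the $\zeta_i$ run through the
roots of unity for which the sum is not zero. They conjectured a similar
statement for the distance from the torsion points of a semi-abelian variety to
a subvariety. After work of Buium \cite{Bu}, this was proved over $\Qb_p$ by
Scanlon \cite{Sc1,Sc2}.

These theorems concern one prime at a time, and they assert that a bound exists
without giving one. Some examples are computed in \cite{Ne}. Data defined over
a number field can be studied at every prime, and Voloch \cite[\S 7]{Vo} raises
the question of how linear forms in roots of unity behave as the place varies.
To our knowledge no general bound in terms of $p$ has been published. We prove
that a fixed power of $p$ is enough.

For linear forms the bound is explicit. Write $\|a\|$ for the largest absolute
value of a complex conjugate of $a$.

\begin{theo}\label{A}
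Let $K\subset\C_p$ be a number field of degree $D$. Let
$a_1,\dots,a_N\in\OO_K$ satisfy $\|a_i\|\le H$, where $H\ge1$, and let
$\zeta_1,\dots,\zeta_N\in\C_p$ be roots of unity. If
$\alpha=\sum a_i\zeta_i$ is not zero, then
$$v(\alpha)\le p^{9DN^4}\log_2(2H).$$
\end{theo}

This applies to the values of a polynomial with $N$ terms at the torsion points
of a torus, whatever its degree and its number of variables.

Next let $A\subset\mathbb P^r$ be an abelian variety over a number field $K$.
Let $X\subset A$ be a closed subset, given in $\mathbb P^r$ by homogeneous
polynomials $f_1,\dots,f_s$ with coefficients in $\OO_K$. Choose an embedding
$K\subset\C_p$. For $P\in A(\C_p)$ put
$$\lambda_X(P)=\min_j v(f_j(P)),$$
where the coordinates of $P$ are integral and one of them is a unit. Thus
$p^{-\lambda_X(P)}$ is the distance from $P$ to $X$.

\begin{theo}\label{B}
There is a constant $c$, depending only on $A\subset\mathbb P^r$ and on the
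equations of $X$, with the following property. For every prime $p$, every
embedding $K\subset\C_p$ and every torsion point $P\in A(\C_p)$ which is not on
$X$,
$$\lambda_X(P)\le p^{c}.$$
\end{theo}

We do not determine the true order of growth, which is probably much smaller.
However, a bound $p^{o(1)}$ is unknown even for $2-\zeta$, and the bound of
Theorem \ref{A} has to grow at least linearly with $N$ (see \S\ref{examples}).

As in \cite{Bu,Sc1} and in Hrushovski's work \cite{Hr}, we use the Frobenius
automorphism, which preserves distances and acts algebraically on unramified
torsion points. Each of its iterates gives one more approximate equation. The
new point is that \emph{the number of iterates needed does not depend on $p$}.
For linear forms this comes from a Wronskian, and for abelian varieties from
the quantitative Mordell--Lang theorem. The resulting system has a fixed number
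of unknowns, and its degree is a power of $p$. An effective Nullstellensatz
then concludes.

A polynomial bound allows us to treat many primes at once. For a torsion point
$\zeta\in\mathbb G_m^n$, let $\delta(\zeta)$ be the least sup-norm of a vector
$e\in\Z^n\setminus\{0\}$ with $\zeta^e=1$. We write $\varphi$ for Euler's
function.

\begin{theo}\label{C}
Let $f\in\Z[X_1^{\pm1},\dots,X_n^{\pm1}]$ have coprime coefficients. For a
torsion point $\zeta$ of order $m$ put
$\mathcal N(\zeta)=|N_{\Q(\zeta)/\Q}f(\zeta)|$. There are constants $C,c>0$,
depending only on $f$, such that the following holds when $\delta(\zeta)\ge C$.
\begin{enumerate}[1.]
\item If $f(\zeta)\ne0$, then for every prime $p$
$$\frac{v(\mathcal N(\zeta))}{\varphi(m)}\le
C\,p^{C}\,\frac{(\log_2 2m)^2}{\delta(\zeta)^{1/n}} .$$
\item Suppose that the zeros of $f$ on $(S^1)^n$ have a Zariski closure of
codimension at least $2$, and that the logarithmic Mahler measure of $f$ is
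positive. Then $\mathcal N(\zeta)$ is not zero and has a prime factor which is
at least $c\,\delta(\zeta)^c/\log_2(2m)$.
\end{enumerate}
\end{theo}

The second part applies, for instance, to $f=1+X_1+X_2$. It rests on the
archimedean theorem of Dimitrov and Habegger \cite{DH}, who used that theorem
to prove cases of Ih's conjecture on integral torsion points. For averages of
the first kind at a fixed prime, compare \cite[\S 5]{GS}.

\section{The problem and the tools}

From now on $\log$ is the logarithm to base $2$. We fix an embedding
$\Qb\subset\C_p$ and write $\OO$ for the valuation ring of $\C_p$. If $f$ is a
polynomial whose coefficients are algebraic integers, $\|f\|$ is the maximum,
over the complex embeddings, of the sum of the absolute values of its
coefficients. We have $\|fg\|\le\|f\|\,\|g\|$, and $\|f\|\ge1$ if $f\neq0$.

We shall often use two elementary facts. A non-zero algebraic integer $a$ in a
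field of degree $D$ divides its norm, so
\begin{equation}\label{liouville}
v(a)\le D\log\|a\| .
\end{equation}
For two distinct roots of unity $\rho,\rho'$ we have
\begin{equation}\label{roots}
v(\rho-\rho')\le1 .
\end{equation}

\subsection{Two examples}\label{examples}

\head{Example 1} Let $p$ be odd, and let $\zeta$ be the $(p-1)$-th root of
unity congruent to $2$. Then $v(2-\zeta)=v(2^{p-1}-1)$. The known bounds for
this valuation have the form $p^{1-o(1)}$; see Stewart \cite{St}. So replacing
the power of $p$ in Theorem \ref{A} by $p^{o(1)}$ would be a major advance on
Fermat quotients.

\head{Example 2} \emph{For every $p$ and every integer $0\le k<N/2$, some
non-zero sum of at most $N$ roots of unity has valuation at least $k$.}

To see this, take $x\in\overline\F_p^{\,N}$ and consider the sum
$\sum[x_i]$ of the Teichm\"uller representatives. Its first $k$ Witt components
are polynomials in $x$ which vanish at $0$. Their zero set therefore has
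dimension at least $N-k>N/2$. On the other hand, if $\sum[x_i]=0$, the non-zero
terms split into minimal vanishing subsums. Each of these has at least two
terms, and by Mann's theorem \cite{Ma} the ratios of its terms lie in a finite
set depending only on $N$. Such points $x$ lie in a finite union of linear
spaces of dimension at most $N/2$, which cannot contain the whole zero set.

\subsection{Removing the roots of unity of $p$-power order}

\begin{lemma}\label{reduction}
Let $\alpha\neq0$ be as in Theorem \ref{A}. There exist a number field $F$, a
power $q>1$ of $p$, an element $\sigma\in\Gal(\Qb_p/\Q_p)$ and a non-zero sum
$\beta=\sum b_i\xi_i$ with at most $N$ terms, such that:
\begin{enumerate}[(i)]
\item $\sigma$ fixes $F$, and $\sigma(\xi)=\xi^q$ for every root of unity $\xi$
of order prime to $p$;
\item $b_i\in\OO_F$, $\|b_i\|\le H$, and the $\xi_i$ are roots of unity of order
prime to $p$;
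\item $\max(q,[F:\Q])\le p^{2D}$ and $v(\alpha)\le v(\beta)+N$.
\end{enumerate}
\end{lemma}

\demo Let $K_v$ be the closure of $K$ in $\C_p$. The image of
$\Gal(\Qb_p/K_v)$ in the abelian group
$\Gal(\Q_p(\mu_\infty)/\Q_p)=\widehat\Z\times\Z_p^\times$ has index $d\le D$.
So it contains all $d$-th powers. Put $q=p^d$ and define $s$ by
$p^s\Z_p=2pd\,\Z_p$. Since $(1+2p\Z_p)^d=1+p^s\Z_p$, the group
$\Gal(\Qb_p/K_v)$ contains:
\begin{itemize}
\item an element $\sigma$ which fixes $\mu_{p^\infty}$ and raises the roots of
unity of order prime to $p$ to the power $q$;
\item for each integer $k\ge0$, an element $\tau_k$ which fixes the roots of
unity of order prime to $p$ and raises those of $p$-power order to the power
$1+kp^s$.
\end{itemize}
Put $F=K(\mu_{p^s})$. Then $[F:\Q]\le pD^2\le p^{2D}$, and (i) holds.

Write $\zeta_i=\xi_i\eta_i$, with $\xi_i$ of order prime to $p$ and $\eta_i$ of
$p$-power order. For each value $\omega$ taken by the $\eta_i^{p^s}$, let
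$\alpha_\omega$ be the sum of the $a_i\zeta_i$ with $\eta_i^{p^s}=\omega$. Then
$\tau_k(\alpha)=\sum_\omega\omega^k\alpha_\omega$. Choose $\omega_0$ with
$\alpha_{\omega_0}\neq0$, and write
$\prod_{\omega\ne\omega_0}(T-\omega)=\sum c_kT^k$. We get
$$\sum_k c_k\tau_k(\alpha)=
\alpha_{\omega_0}\prod_{\omega\ne\omega_0}(\omega_0-\omega).$$
The left side has valuation at least $v(\alpha)$. By \eqref{roots},
$v(\alpha)\le v(\alpha_{\omega_0})+N$. Finally let $j$ be an index which occurs
in $\alpha_{\omega_0}$, and put $\beta=\alpha_{\omega_0}/\eta_j$. Its
coefficients $b_i=a_i\eta_i/\eta_j$ lie in $\OO_F$ and satisfy
$\|b_i\|\le H$. \fin

\subsection{Two algebraic lemmas}

We use the following form of Koll\'ar's theorem \cite[Corollary 1.7]{Ko}.
\emph{Let $f_1,\dots,f_s$ be polynomials in $n$ variables over a field, of
degree at most $d$, where $d\ge3$. If $g$ vanishes at their common zeros over
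the algebraic closure, then $g^{e'}=\sum g_jf_j$ with $e'\le2d^n$ and
$\deg(g_jf_j)\le2d^n(1+\deg g)$.} Koll\'ar excludes polynomials of degree $2$.
One reduces to the case where all the degrees equal $d$ by replacing each $f_j$
with the two polynomials $z_1^kf_j$ and $(z_1+1)^kf_j$, for $k=d-\deg f_j$.

\begin{lemma}\label{null}
Let $F$ be a number field and let $f_1,\dots,f_s,G\in\OO_F[z_1,\dots,z_n]$,
with $G\ne0$ and $\deg f_j\le d$, where $d\ge3$. Let $R\in F[z_1]$ be non-zero.
Suppose that $GR$ vanishes at the common zeros of the $f_j$ in $\Qb^n$. Put
$$e=2d^n,\qquad M=\bigl(1+e(1+\deg G+\deg R)\bigr)^n,\qquad
B=\max\bigl(\|G\|^e,\|f_1\|,\dots,\|f_s\|\bigr).$$
Then there is a non-zero $U\in\OO_F[z_1]$ of degree at most $e\deg R$, each of
whose coefficients $u$ satisfies $\|u\|\le(MB)^M$, such that
$$\min_j v(f_j(x))\le e\,v(G(x))+v(U(x_1))\qquad\text{for all }x\in\OO^n .$$
\end{lemma}

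\demo Apply Koll\'ar's theorem to $g=GR$, and let $e'\le e$ be the exponent it
gives. Consider the equation
$$G^{e'}U=\sum g_jf_j,\qquad \deg U\le e'\deg R,\quad
\deg(g_jf_j)\le e(1+\deg G+\deg R),$$
whose unknowns are the coefficients of $U\in F[z_1]$ and of the $g_j$. It is a
homogeneous linear system of at most $M$ equations. Its coefficients are
elements $a\in\OO_F$ with $\|a\|\le B$, and it has a solution with
$U=R^{e'}\ne0$. By Cramer's rule, the solutions are spanned by vectors whose
non-zero entries are, up to sign, minors of the system. One of these vectors
has $U\ne0$. Its entries lie in $\OO_F$ and have size at most $(MB)^M$. For
this solution the $g_j(x)$ belong to $\OO$, which gives the inequality. \fin

The second lemma bounds the number of equations that we shall need. Its proof
is a Wronskian argument of the kind used by Bombieri, Mueller and Zannier
\cite{BMZ}.

Let $N\ge2$ and $q\ge2$ be integers, let $b_1,\dots,b_N$ be non-zero algebraic
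numbers, and put $L=\frac{N(N-1)}2+1$. The variables are $z_1,\dots,z_{N-1}$,
and we set $z_N=1$. For $I\subset\{1,\dots,N\}$ and $0\le j<L$ define
\begin{equation}\label{system}
f_{I,j}=\sum_{i\in I}b_iz_i^{q^j},\qquad f_j=f_{\{1,\dots,N\},j},\qquad
G=\prod_{j=0}^{L-1}\ \prod_{\emptyset\ne I\ne\{1,\dots,N\}}f_{I,j}.
\end{equation}

\begin{lemma}\label{finite}
The set $Z=\{z\in\Qb^{N-1}: f_0(z)=\dots=f_{L-1}(z)=0,\ G(z)\ne0\}$ has at most
$q^{L(N-1)}$ elements.
\end{lemma}

\demo It is enough to show that $Z$ is finite. Its points are then isolated
common zeros of polynomials of degree at most $q^L$, and B\'ezout's theorem
gives the bound.

Suppose that $Z$ is infinite. Its closure contains an irreducible curve on
which $G$ is not identically zero. In the function field of this curve the
$z_i$ are non-zero, since they divide $G$. Partition $\{1,\dots,N\}$ into
classes $I_1,\dots,I_r$, two indices being in the same class when the ratio of
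the corresponding $z_i$ is constant. Since $z_N=1$ and some $z_i$ is not
constant, $r\ge2$. Choose one function $y_k$ in each class. Then $f_{I_k,j}$ is
a constant multiple of $y_k^{q^j}$, and the constant is not zero because
$G\neq0$. So $y_1^m,\dots,y_r^m$ are linearly dependent over $\Qb$ for each of
the $L$ values $m=q^j$.

Let $\partial$ be a non-zero derivation of the function field over $\Qb$, and
put $u_k=\partial y_k/y_k$. The $u_k$ are pairwise distinct. By induction on
$l$, the quotient $\partial^l(y_k^m)/y_k^m$ is a polynomial in $m$ of degree at
most $l$, in which $m^l$ has coefficient $u_k^l$. Hence
$$\det\bigl(\partial^l(y_k^m)/y_k^m\bigr)_{0\le l<r,\ 1\le k\le r}$$
is a polynomial in $m$ of degree exactly $r(r-1)/2<L$. Its leading coefficient
is the Vandermonde determinant of the $u_k$. It cannot vanish for $L$ values of
$m$, and this is a contradiction. \fin

\section{Results and applications}

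\subsection{The case of one variable}

\begin{prop}\label{one}
Let $U\in\Z[T]$ have degree at most $m$, where $m\ge1$. Let $\xi$ be a root of
unity of order prime to $p$ with $U(\xi)\ne0$. Then
$$v(U(\xi))\le 2p\,m\,(m+\log\|U\|).$$
\end{prop}

\demo Write $U$ as an integer $u$ times a product of primitive irreducible
polynomials $Q\in\Z[T]$. We have $v(u)\le\log\|U\|$. Comparing Mahler measures
gives $\|Q\|\le2^m\|U\|$ for each factor.

If $Q$ is $\pm T$ or a cyclotomic polynomial up to sign, then
$v(Q(\xi))\le\deg Q$ by \eqref{roots}. Otherwise $Q(T)$ and $Q(T^p)$ are
coprime. Indeed, if they were not, the roots of $Q$ would form a finite set
stable under $x\mapsto x^p$, and they would be zero or roots of unity. Their
resultant is therefore a non-zero integer. It lies in the ideal of $\Z[T]$
which they generate, and its absolute value is at most $\|Q\|^{(p+1)\deg Q}$.
Now $\xi^p$ is conjugate to $\xi$ over $\Q_p$, so $v(Q(\xi^p))=v(Q(\xi))$. It
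follows that
$$v(Q(\xi))\le(p+1)\deg Q\,(m+\log\|U\|).$$
Adding up, we get $v(U(\xi))\le(p+2)m(m+\log\|U\|)$. \fin

\subsection{Proof of the inequality for linear forms}

Theorem \ref{A} follows from Lemma \ref{reduction} and the next statement with
$t=p^{2D}$, because
$p^{8DN^4}\log(2H)+N\le p^{9DN^4}\log(2H)$.

\begin{theo}\label{core}
Let $F$, $q$, $\sigma$ and $\beta=\sum_{i=1}^Nb_i\xi_i\ne0$ satisfy conditions
(i) and (ii) of Lemma \ref{reduction}. Let $t\ge\max(q,[F:\Q])$ and
$h=\log(2H)$. Then
$$v(\beta)\le \kappa_N:=t^{4N^4}h .$$
\end{theo}

\demo We use induction on $N$. The case $N=1$ is \eqref{liouville}. Let
$N\ge2$. If a non-empty proper subsum of $\beta$ is zero, then $\beta$ equals a
shorter sum and we are done. So we may assume that all these subsums are
non-zero. In particular all the $b_i$ are non-zero. By induction, each of these
subsums has valuation at most $\kappa_{N-1}$. Dividing by $\xi_N$, we may also
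assume that $\xi_N=1$.

Put $E=t^{N^3}$. Note that $E\ge256$, $p\le t$, $t^{2N}\le\sqrt E$ and
$\log(NH)\le Nh$.

\head{Step 1} The Frobenius equations.

Take the polynomials \eqref{system} and the point
$\xi=(\xi_1,\dots,\xi_{N-1})$. By (i),
$$f_{I,j}(\xi)=\sigma^j\Bigl(\sum_{i\in I}b_i\xi_i\Bigr).$$
The polynomial $G$ has at most $L2^N\le4^N\le\sqrt E$ factors. Therefore
\begin{equation}\label{values}
v(f_j(\xi))=v(\beta)\quad(0\le j<L),\qquad
v(G(\xi))\le\sqrt E\,\kappa_{N-1}.
\end{equation}

\head{Step 2} Elimination.

Fix $i\le N-1$ and put $R=\prod_{z\in Z}(T-z_i)$, with $Z$ as in Lemma
\ref{finite}. The set $Z$ is stable under $\Gal(\Qb/F)$, so $R\in F[T]$. The
product of $G$ and of $R$, evaluated at the $i$-th variable, vanishes at all
the common zeros of the $f_j$. We apply Lemma \ref{null} to this variable, with
$n=N-1$ and $d=q^L$.

Since $2\le L\le N^2/2$, we have $d\ge4$ and
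$$\deg R\le e\le t^{1+(N-1)N^2/2}\le\sqrt E,\qquad
\deg G\le\sqrt E\,t^{N^2/2}\le E/4 .$$
Hence $M\le E^{2N-2}$ and $\log M\le2(\log E)^2\le E$. We also have
$\|G\|\le(NH)^{\sqrt E}$, so $\log B\le ENh$. Thus
$M\log(MB)\le E^{2N}h$. The lemma provides a non-zero $U_i\in\OO_F[T]$ with
$\deg U_i\le E$ and $\log\|U_i\|\le2E^{2N}h$. By \eqref{values},
$$v(\beta)\le E\,\kappa_{N-1}+v(U_i(\xi_i)).$$

Let $V_i\in\Z[T]$ be the norm of $U_i$ from $F$ to $\Q$. It is the product of
$U_i$ and a polynomial whose coefficients are algebraic integers. Therefore
\begin{equation}\label{elim}
v(\beta)\le E\,\kappa_{N-1}+v(V_i(\xi_i)),\qquad
\deg V_i\le tE,\qquad\log\|V_i\|\le2tE^{2N}h .
\end{equation}

\head{Step 3} Conclusion.

Suppose first that $V_i(\xi_i)\ne0$ for some $i$. Proposition \ref{one} with
$m=tE$ gives
$$v(V_i(\xi_i))\le2t\cdot tE\cdot3tE^{2N}h\le E^{2N+2}h\le t^{3N^4}h .$$
Moreover $E\kappa_{N-1}=t^{N^3+4(N-1)^4}h\le t^{4N^4-1}h$. By \eqref{elim},
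$$v(\beta)\le2t^{4N^4-1}h\le\kappa_N .$$

Suppose now that $V_i(\xi_i)=0$ for all $i\le N-1$. Each $\xi_i$ then has degree
at most $tE$ over $\Q$, so $\beta$ lies in a number field of degree at most
$t(tE)^{N-1}$. Since $\beta\neq0$ and $\|\beta\|\le NH$, inequality
\eqref{liouville} gives
$$v(\beta)\le t^NE^{N-1}Nh\le E^Nh\le\kappa_N .$$
This completes the induction. \fin

\subsection{Abelian varieties}

In this paragraph we prove Theorem \ref{B}. Let $g=\dim A$. We may replace $K$
by a finite extension. We may also discard finitely many primes, because at any
one place $\lambda_X$ is bounded on the torsion points outside $X$ by Scanlon's
theorem \cite{Sc2}. The letter $c$ denotes constants which depend neither on
$p$, nor on the embedding of $K$, nor on the point under consideration.

\subsubsection{Distances and cosets}

After discarding finitely many primes, we may assume that $p$ is odd and
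unramified in $K$, that $A\subset\mathbb P^r$ extends to an abelian scheme at
$p$, and that the finitely many morphisms used below extend as well. We choose
coordinates in which the origin is $(1:0:\dots:0)$, and we write $\lambda_0$ for
the function attached to the origin. Functions $\lambda_Y$ are defined in the
same way for closed subsets $Y$ of a power or a quotient of $A$. Let $K_v$ be
the closure of $K$ in $\C_p$, and let $K_v^{\rm nr}$ be its maximal unramified
extension. We need three standard facts.

\begin{enumerate}[(a)]
\item If $Y$ is defined over $K$, then $\lambda_Y$ is invariant under
$\Gal(\Qb_p/K_v)$.

\item For fixed closed subsets and a fixed morphism $\pi$, an inclusion of sets
$Y\subset Y_1\cup\dots\cup Y_s$ gives $\lambda_Y\le c\sum\lambda_{Y_i}$, and
$\lambda_{\pi^{-1}(Y)}\le c\,\lambda_Y\circ\pi$. This holds outside finitely
many primes, by the Nullstellensatz on the integral models. In particular, the
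choice of equations does not matter.

\item Let $Q\ne0$ be a torsion point. If $\lambda_0(Q)>0$, then $Q$ has order
$p^k$ for some $k\geq1$, and $\lambda_0(Q)\le1/(p^{k-1}(p-1))$.
\end{enumerate}

Let us recall the proof of (c). The torsion of the formal group is $p$-primary.
Multiplication by $p$ in this group is the sum of $px$, of terms of degree at
least $2$ which are divisible by $p$, and of terms of degree at least $p$. If
$\mu=\lambda_0(Q)>0$, it follows that $\lambda_0(pQ)\ge\min(1+\mu,p\mu)$, and
that $\lambda_0(pQ)=1+\mu$ when $\mu>1/(p-1)$. This gives the case $k=1$, and
then the general case by induction.

By a \emph{coset} we mean a translate of an abelian subvariety of $A_{\Qb}$. We
shall use two theorems.

\begin{enumerate}[(T1)]
\item (R\'emond \cite{Re}.) There is an integer $S\geq1$, depending only on $A$
and $X$, with the following property. For every subgroup
$\Gamma\subset A(\Qb)$ with $\dim_\Q\Gamma\otimes\Q\le2g$, the set
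$X(\Qb)\cap\Gamma$ is covered by at most $S$ cosets contained in $X$.

\item (Bogomolov \cite{Bog}; see also \cite{BZ}.) The maximal cosets contained
in $X$ are translates of finitely many abelian subvarieties.
\end{enumerate}

Let $\mathcal B$ be the set of non-zero abelian subvarieties which occur in
(T2). For $B\in\mathcal B$, the closed set $\{x:x+B\subset X\}$ is the inverse
image of a closed subset $Y_B$ under the quotient map $\pi_B:A\to A/B$. The
closed set
$$X^+=\bigcup_{B\in\mathcal B}\pi_B^{-1}(Y_B)\subset X$$
contains every coset of positive dimension which lies in $X$. By (T1), the set
$\Sigma$ of torsion points of $X\setminus X^+$ is finite. Put
$X^*=X^+\cup\Sigma$. We enlarge $K$ so that all these objects are defined over
$K$.

\subsubsection{Linear relations with large coefficients}

\begin{lemma}\label{relations}
Fix an integer $L\geq1$ and a closed subset $Y\subset A^L$ defined over $K$.
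There is a constant $c$ such that the following holds for all but finitely many
$p$. Let $T\ge2$. Let $\mathcal R$ be a set of at most $L$ non-zero vectors of
$\Z^L$, with entries at most $T$ in absolute value. Suppose that every
$(z_j)\in X(\Qb)^L$ satisfying
\begin{equation}\label{rel}
\sum_j\rho_jz_j=0\qquad\text{for all }\rho\in\mathcal R
\end{equation}
belongs to $Y$. Then every $(P_j)\in A(\C_p)^L$ satisfying \eqref{rel}
satisfies
$$\min_j\lambda_X(P_j)\le T^c\bigl(1+\lambda_Y((P_j)_j)\bigr).$$
\end{lemma}

\demo Subtraction on the abelian scheme is described by finitely many
$(r+1)$-tuples of bihomogeneous forms over $\OO_K$, of positive bidegree. Each
tuple represents $x-y$ wherever it does not vanish. At every point of the
special fibre of $A\times A$, at least one of the tuples does not vanish.

Scale each $P_j$ so that its coordinates lie in $\OO$ and one of them equals
$1$. We work in the corresponding affine chart of $(\mathbb P^r)^L$, which has
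$n=Lr$ coordinates. Let $x\in\OO^n$ be the point given by $(P_j)$.

Let $\rho\in\mathcal R$. By repeated doubling, $\sum\rho_jz_j$ can be computed
from the $z_j$ and the origin with $O(\log T)$ subtractions. At each step we
choose a tuple of forms which does not vanish at the reduction of the pair of
points arising from $(P_j)$. Composing these tuples gives polynomials
$\Phi^\rho=(\Phi^\rho_0,\dots,\Phi^\rho_r)$ over $\OO_K$ in the $n$
coordinates. They have the following properties.
\begin{itemize}
\item Their degrees and the numbers $\log\|\Phi^\rho_i\|$ are at most $T^c$.
Indeed, each step multiplies a common bound for these quantities by at most a
constant.
\item If $z\in A^L$ lies in the chart and $\Phi^\rho(z)\ne0$, then
$\Phi^\rho(z)$ represents $\sum\rho_jz_j$. Indeed, if an intermediate tuple
vanished at $z$, so would the last one.
\item The vector $\Phi^\rho(x)$ has a unit coordinate and represents the origin.
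So $\Phi^\rho_0(x)$ is a unit and $\Phi^\rho_i(x)=0$ for $i\ge1$.
\end{itemize}

We may assume that $\lambda_Y((P_j))$ is finite. Let $G_0$ be one of the fixed
equations of $Y$ in the chart with $v(G_0(x))=\lambda_Y((P_j))$, and put
$G=G_0\prod_\rho\Phi_0^\rho$. Consider the system formed by the equations of
$X$ in each of the $L$ factors and by the $\Phi_i^\rho$ with $i\ge1$. A
solution at which $\prod_\rho\Phi_0^\rho\ne0$ is a point of $X^L$ satisfying
\eqref{rel}, so it lies in $Y$. Hence $G$ vanishes at every solution.

We apply Lemma \ref{null} with $F=K$ and $R=1$. Since $n$ is fixed, the numbers
$e$, $M$ and $\log B$ are at most $T^c$. The polynomial $U$ is a non-zero
element of $\OO_K$, and $v(U)\le T^c$ by \eqref{liouville}. At the point $x$,
the least valuation of an equation of the system is $\min_j\lambda_X(P_j)$,
while $v(G(x))=\lambda_Y((P_j))$. The inequality follows. \fin

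We shall apply this lemma to Galois conjugates of a torsion point. In the
ramified case they are supplied by the next lemma, whose first case is an
argument of Boxall \cite{Box}.

\begin{lemma}\label{conjugates}
Assume that $p>S^2+1$. Let $P$ be a torsion point which is not defined over
$K_v^{\rm nr}$. Then $P$ has $S+1$ distinct conjugates over $K_v^{\rm nr}$ whose
differences are killed by $p^{4g^2+1}$.
\end{lemma}

\demo Let $\mathcal I=\Gal(\Qb_p/K_v^{\rm nr})$. For $\tau\in\mathcal I$, the
point $\tau P-P$ reduces to the origin, so its order is a power of $p$. Let
$K_1=K_v^{\rm nr}(A[p])$. This is a Galois extension of $K_v^{\rm nr}$ of degree
at most $p^{4g^2}$.

\head{First case} $P$ is not defined over $K_1$.

Take $\tau$ fixing $K_1$ such that $Q=\tau P-P$ has order $p^k$, with $k\ge1$.
On the Tate module $T_pA$ we have $\tau=1+p\nu$ for some endomorphism $\nu$.
Since $p$ is odd,
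$$\sum_{i<p^{k-1}}\tau^i=\sum_{l\ge1}\binom{p^{k-1}}{l}(p\nu)^{l-1}
\equiv p^{k-1}\pmod{p^k}.$$
So $\tau'=\tau^{p^{k-1}}$ satisfies $\tau'P=P+Q'$, where $Q'=p^{k-1}Q$ has order
$p$. As $\tau'$ fixes $Q'$, the $p$ points $P+iQ'$ are distinct conjugates of
$P$. We have $p>S$, so this case is settled.

\head{Second case} $P$ is defined over $K_1$.

All the points $\tau P-P$ are then defined over $K_1$. Suppose that one of them
has order $p^k>1$. Its value under $\lambda_0$ is positive and lies in the value
group of $K_1$. By (c), $p^{k-1}\le p^{4g^2}$. So all these points are killed by
$p^{4g^2+1}$.

Let $\ell$ be the number of conjugates of $P$, and choose $\tau$ with
$\tau P\neq P$. The point $\tau P-P$ is defined over an extension of
$K_v^{\rm nr}$ of degree at most $\ell^2$. By (c),
$0<\lambda_0(\tau P-P)\le1/(p-1)$. Hence $\ell^2\ge p-1>S^2$. \fin

\subsubsection{Proof of Theorem \ref{B}}

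We use induction on $g$, the case $g=0$ being trivial. We assume that
$p>S^2+1$. Let $P$ be a torsion point which is not on $X$. The first two steps
prove that
\begin{equation}\label{key}
\lambda_X(P)\le p^c\,(1+\lambda_{X^*}(P)).
\end{equation}

\head{Step 1} The point $P$ is defined over $K_v^{\rm nr}$.

Let $\sigma$ be the Frobenius automorphism of $K_v^{\rm nr}/K_v$. Let
$W(T)=\sum_{k=0}^{2g}w_kT^k\in\Z[T]$ be the characteristic polynomial of
Frobenius on the reduction of $A$. It is monic, and its roots have absolute
value $\sqrt q$, where $q\le p^{[K:\Q]}$ is the size of the residue field. So
$|w_k|\le p^c$. The torsion point $W(\sigma)P$ reduces to the origin and is
defined over $K_v^{\rm nr}$, whose value group is $\Z$. By (c) it is zero.

By van der Waerden's theorem there is an integer $L$, depending only on $S$ and
$g$, such that every colouring of $\{0,\dots,L-1\}$ with $S$ colours has a
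monochromatic arithmetic progression with $2g+1$ terms. The points
$P_j=\sigma^jP$, for $0\le j<L$, satisfy the relations
\begin{equation}\label{recurrence}
\sum_{k=0}^{2g}w_kz_{j+k}=0\qquad(0\le j\le L-1-2g).
\end{equation}

We claim that every $(z_j)\in X(\Qb)^L$ satisfying \eqref{recurrence} has a
coordinate in $X^*$. Since $W$ is monic, all the $z_j$ lie in the group
generated by $z_0,\dots,z_{2g-1}$. By (T1) they are covered by at most $S$
cosets contained in $X$. Hence there are $a\geq0$ and $b\ge1$ such that
$z_a,z_{a+b},\dots,z_{a+2gb}$ lie in one of these cosets.

If this coset has positive dimension, then $z_a\in X^+$. Otherwise these $2g+1$
points are equal. Let $W_b\in\Z[T]$ be the monic polynomial whose roots are the
$b$-th powers of those of $W$. Then $W(T)$ divides $W_b(T^b)$ in $\Z[T]$, so
\eqref{recurrence} gives $W_b(1)z_a=0$. We have $W_b(1)\ne0$ because $q>1$. So
$z_a$ is a torsion point of $X$, and it lies in $X^*$. This proves the claim.

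We now apply Lemma \ref{relations} to the set
$Y=\bigcup_j\{z\in A^L:z_j\in X^*\}$, which does not depend on $p$. By (a) and
(b), we have $\lambda_X(P_j)=\lambda_X(P)$ and
$\lambda_Y((P_j))\le c\,\lambda_{X^*}(P)$. This gives \eqref{key}.

\head{Step 2} The point $P$ is not defined over $K_v^{\rm nr}$.

Let $P_0,\dots,P_S$ be the conjugates given by Lemma \ref{conjugates}. They
satisfy the relations
$$p^{4g^2+1}(z_j-z_0)=0\qquad(1\le j\le S).$$
Any points $z_0,\dots,z_S\in X(\Qb)$ satisfying these relations generate a group
of rank at most $1$. By (T1), two of them lie in the same coset contained in
$X$. These two points are either equal or in $X^+$. So $(z_j)$ belongs to
$$Y=\bigcup_j\{z_j\in X^*\}\ \cup\ \bigcup_{i<j}\{z_i=z_j\}\subset A^{S+1}.$$
For $i\ne j$ we have $\lambda_0(P_i-P_j)\le1$ by (c). By (a) and (b), it follows
that $\lambda_Y((P_j))\le c\,(1+\lambda_{X^*}(P))$. Lemma \ref{relations} again
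gives \eqref{key}.

\head{Step 3} The distance to $X^*$.

By (b),
$$\lambda_{X^*}(P)\le c\sum_{B\in\mathcal B}\lambda_{Y_B}(\pi_BP)
+c\sum_{x\in\Sigma}\lambda_0(P-x).$$
Since $P\notin X$, each $P-x$ is a non-zero torsion point. By (c), the terms of
the second sum are at most $1$. For the same reason $\pi_BP$ is a torsion point
of $A/B$ which is not on $Y_B$. As $\dim A/B<g$, the induction hypothesis bounds
the terms of the first sum by $p^c$. Together with \eqref{key}, this proves the
theorem. \fin

\subsection{Application to the prime factors of norms}

We now prove Theorem \ref{C}. We lower the degree of a sparse polynomial by
means of Dirichlet's theorem, a device due to Canetti et al.\ \cite{Ca}. The
\emph{width} of a Laurent polynomial in one variable is the difference between
its largest and smallest exponents.

\begin{lemma}\label{average}
Let $Q\in\OO[T^{\pm1}]$ have width at most $w$, and suppose that one of its
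coefficients is a unit. For every $\kappa>0$ and every $m\ge1$,
$$\sum_{\rho^m=1}\min\bigl(\kappa,v(Q(\rho))\bigr)\le w\,(\kappa+\log m).$$
\end{lemma}

\demo By Gauss's lemma, $v(Q(\rho))=\sum_\theta v(\rho-\theta)$, where $\theta$
runs through the non-zero roots of $Q$ in $\OO$, with multiplicity. There are at
most $w$ of them. Fix $\theta$, and let $\rho_0$ be an $m$-th root of unity
closest to it. For $\rho\ne\rho_0$ we have
$v(\rho-\theta)\le v(\rho-\rho_0)$, and these last valuations add up to
$v(m)\le\log m$. So
$\sum_\rho\min(\kappa,v(\rho-\theta))\le\kappa+\log m$. It remains to sum over
$\theta$. \fin

\noindent\underline{\textit{Proof of Theorem \ref{C}}}: Put
$\delta=\delta(\zeta)$. Write $\zeta=(\omega^{b_1},\dots,\omega^{b_n})$, where
$\omega\in\C_p$ is a primitive $m$-th root of unity.

Suppose that $f(\zeta)\ne0$. Its conjugates $f(\zeta^a)$, for
$a\in(\Z/m\Z)^\times$, are also non-zero. By Theorem \ref{A} their valuations
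are at most $\kappa=p^{C_0}$, where $C_0$ depends only on $f$. Hence
$$v(\mathcal N(\zeta))\le\Theta:=
\sum_{a\in\Z/m\Z}\min\bigl(\kappa,v(f(\zeta^a))\bigr).$$

Let $r\ge1$ bound the sup-norm of the difference of any two exponents of $f$.
Assume that $\delta>r$, and let $y$ be the largest integer with $ry^n<\delta$.
Then $2y\ge(\delta/r)^{1/n}$. By Dirichlet's theorem there are integers $u$ and
$b_1',\dots,b_n'$ with
$$1\le u\le y^n,\qquad b_i'\equiv ub_i\pmod m,\qquad|b_i'|\le m/y .$$
For $a\in\Z/m\Z$ put
$$Q_a(T)=f(\zeta_1^aT^{b_1'},\dots,\zeta_n^aT^{b_n'}).$$
If $e\ne e'$ are exponents of $f$, then $u(e-e')$ has sup-norm less than
$\delta$. So $\zeta^{u(e-e')}\ne1$, and
$\langle b',e\rangle\ne\langle b',e'\rangle$. The coefficients of $Q_a$ are
therefore those of $f$ multiplied by roots of unity, and one of them is a unit.
The width of $Q_a$ is at most $nrm/y$, and $Q_a(\omega^k)=f(\zeta^{a+uk})$.

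We apply Lemma \ref{average} to each $Q_a$ and sum over $a$. Every residue class
modulo $m$ occurs exactly $m$ times as $a+uk$, so
$$\Theta\le\frac{nrm}{y}\,(p^{C_0}+\log m).$$
Since $m/\varphi(m)\le\log(2m)$, this proves the first part.

Now assume the hypotheses of the second part, and let $\mu>0$ be the logarithmic
Mahler measure of $f$. The theorem of Dimitrov and Habegger
\cite[Theorem 1.1]{DH} states that $f(\zeta)\ne0$ when $\delta(\zeta)$ is large,
and that $\varphi(m)^{-1}\ln\mathcal N(\zeta)$ tends to $\mu$ as
$\delta(\zeta)\to\infty$. For large $\delta$ we thus have
$\mathcal N(\zeta)>1$. Let $x$ be its largest prime factor. Summing the first
part over the primes $p\le x$, we obtain
$$\frac\mu2\le\frac{\ln\mathcal N(\zeta)}{\varphi(m)}
\le C\,x^{C+2}\,\frac{(\log2m)^2}{\delta^{1/n}} .$$
Since $2/(C+2)\le1$, this gives $x\ge c\,\delta^c/\log(2m)$ for a suitable
$c>0$. \fin

\head{Remark} Example 2 and Theorem \ref{A} leave a wide gap. For fixed $p$, we
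do not know whether the valuation of a non-zero sum of $N$ roots of unity is
bounded by a polynomial in $N$.

\begin{thebibliography}{BMZ}

\bibitem[Bog]{Bog} F.~A. Bogomolov, \emph{Points of finite order on an abelian
variety}, Math. USSR Izv. \textbf{17} (1981), 55--72.

\bibitem[BMZ]{BMZ} E. Bombieri, J. Mueller and U. Zannier, \emph{Equations in
one variable over function fields}, Acta Arith. \textbf{99} (2001), 27--39.

\bibitem[BZ]{BZ} E. Bombieri and U. Zannier, \emph{Heights of algebraic points
on subvarieties of abelian varieties}, Ann. Scuola Norm. Sup. Pisa (4)
\textbf{23} (1996), 779--792.

\bibitem[Box]{Box} J. Boxall, \emph{Autour d'un probl\`eme de Coleman}, C. R.
Acad. Sci. Paris S\'er. I \textbf{315} (1992), 1063--1066.

\bibitem[Bu]{Bu} A. Buium, \emph{An approximation property for Teichm\"uller
points}, Math. Res. Lett. \textbf{3} (1996), 453--457.

\bibitem[Ca]{Ca} R. Canetti, J. Friedlander, S. Konyagin, M. Larsen, D. Lieman
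and I. Shparlinski, \emph{On the statistical properties of Diffie--Hellman
distributions}, Israel J. Math. \textbf{120} (2000), 23--46.

\bibitem[DH]{DH} V. Dimitrov and P. Habegger, \emph{Galois orbits of torsion
points near atoral sets}, arXiv:1909.06051.

\bibitem[GS]{GS} R. Gualdi and M. Sombra, \emph{Heights of complete
intersections in toric varieties}, arXiv:2412.16308.

\bibitem[Hr]{Hr} E. Hrushovski, \emph{The Manin--Mumford conjecture and the
model theory of difference fields}, Ann. Pure Appl. Logic \textbf{112} (2001),
43--115.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Sharp effective Nullstellensatz}, J. Amer.
Math. Soc. \textbf{1} (1988), 963--975.

\bibitem[Ma]{Ma} H.~B. Mann, \emph{On linear relations between roots of unity},
Mathematika \textbf{12} (1965), 107--117.

\bibitem[Ne]{Ne} A.~R.~B. Neira, \emph{Power series in $p$-adic roots of unity},
Ph.D. thesis, University of Texas at Austin, 2002.

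\bibitem[Re]{Re} G. R\'emond, \emph{D\'ecompte dans une conjecture de Lang},
Invent. Math. \textbf{142} (2000), 513--545.

\bibitem[Sc1]{Sc1} T. Scanlon, \emph{$p$-adic distance from torsion points of
semi-abelian varieties}, J. reine angew. Math. \textbf{499} (1998), 225--236.

\bibitem[Sc2]{Sc2} T. Scanlon, \emph{The conjecture of Tate and Voloch on
$p$-adic proximity to torsion}, Internat. Math. Res. Notices (1999), no.~17,
909--914.

\bibitem[St]{St} C.~L. Stewart, \emph{On divisors of Lucas and Lehmer numbers},
Acta Math. \textbf{211} (2013), 291--314.

\bibitem[TV]{TV} J. Tate and J.~F. Voloch, \emph{Linear forms in $p$-adic roots
of unity}, Internat. Math. Res. Notices (1996), no.~12, 589--601.

\bibitem[Vo]{Vo} J.~F. Voloch, \emph{The $p$-adic distance of special points to
subvarieties}, arXiv:2510.08786.

\end{thebibliography}

\end{document}
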